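\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,esint,hyperref}

\newcommand{\rn}{{\mathbb{R}^n}}
\newcommand{\W}{\Omega}
\newcommand{\w}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Hs}{\widetilde H^s(\Omega)}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\refine}{refine}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Optimal adaptivity for the fractional Dirichlet problem]{Optimal adaptive finite elements for the nonhomogeneous fractional Dirichlet problem with arbitrary data}
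\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compare the standard adaptive finite element method for the fractional Laplacian with the best possible bisection mesh. Up to a fixed factor in the number of elements, the adaptive errors in the solution and in its nonlocal normal derivative never exceed the energy error plus the classical data oscillation of any competing mesh. This holds for every square integrable right hand side, with a factor that does not depend on the data. The result covers all orders $0<s<1$, all dimensions $n\ge2$, all polynomial degrees and all bulk parameters below one. The main step is a substitute for the efficiency of the residual estimator: every mesh has a refinement of comparable cardinality on which the estimator is bounded by the total error of the original mesh.
\end{abstract}

\maketitle

\section{Introduction and preliminaries}

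A particle driven by a stable L\'evy process leaves a bounded set by jumping, and it may land anywhere outside. The operator associated with such a process is the fractional Laplacian of order $s\in(0,1)$,
\[
Au(x):=(-\Delta)^su(x)=\mathrm{P.V.}\int_\rn (u(x)-u(y))\,K(x-y)\,dy,\qquad K(x)=\frac{C(n,s)}{|x|^{n+2s}}.
\]
Accordingly, its Dirichlet problem carries data on the whole complement of the domain:
\begin{equation}\label{eq:dirichlet}
\left\{\begin{array}{rl}(-\Delta)^su=f&\text{in }\W,\\ u=g&\text{in }\W^c.\end{array}\right.
\end{equation}
The role of the flux is taken by the nonlocal normal derivative \cite{DRV},
\[
\mathcal N_su(x)=\int_\W(u(x)-u(y))\,K(x-y)\,dy,\qquad x\in\W^c.
\]

Acosta, Borthagaray and Heuer \cite{ABH} introduced a finite element method that approximates both $u$ and $\mathcal N_su$, and proved convergence of order $h^{1/2-\eps}$ on quasi-uniform meshes. This order reflects the singularity of $u$ at the boundary. Graded meshes do better \cite{AB,BN}, but one has to know the singularities in order to design them. Adaptive methods \cite{NvPZ,AG,FMP} are meant to find a good mesh without that knowledge, and the basic question about them is whether they actually do.

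For the Poisson equation, the adaptive loop with D\"orfler marking \cite{Doerfler} attains every algebraic rate that is possible for the sum of the energy error and the data oscillation \cite{Ste07,CKNS}. Diening and Storn \cite{DS} recently showed this for every bulk parameter below one. A comparison with each individual mesh, known as instance optimality, was obtained in \cite{BDD} by adding a coarsening step, and in \cite{DKS} for a modified maximum strategy in the plane. These results use that the estimator is \emph{efficient}, that is, bounded by the error plus the oscillation.

For the fractional Laplacian, the closest work is that of Faustmann, Melenk and Praetorius \cite{FMP}. For linear elements and small bulk parameters, they prove that a weighted residual estimator decays at the best algebraic rate that is possible \emph{for the estimator}. Their efficiency bound requires $s\le1/2$ and involves a stronger norm of the error. It is thus left open whether some other meshes produce a much smaller error. The same difficulty is familiar from boundary elements, where efficiency is listed as an open question in \cite{CFPP} and the description of the approximation classes in \cite{Gantumur}.

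Our aim is to settle this question for \eqref{eq:dirichlet} without structural assumptions on the data. Let $\T_\ell$ be the meshes generated by the standard adaptive loop, and let $u_\ell$ and $\lambda_\ell$ be the resulting approximations of $u$ and $\lambda=\mathcal N_su$. We prove (Theorem \ref{teo:main}) that there is a constant $C$, \emph{independent of the data}, such that
\begin{equation}\label{eq:intro}
\|u-u_\ell\|_s+\|\lambda-\lambda_\ell\|_{\Lambda}\le \min_{\#\T\le \#\T_\ell/C}\Big(\|u-u_\T\|_s+\osc(\T)\Big).
\end{equation}
Here $\|\cdot\|_s$ is the energy norm, $\Lambda$ is the dual of $H^s(\W^c)$, and $u_\T$ is the Galerkin solution on a bisection mesh $\T$. The term $\osc(\T)$ is the usual elementwise oscillation of the right hand side, after the exterior datum has been lifted. That right hand side only needs to be in $L^2(\W)$. Data that merely have finite energy are treated in Section \ref{sec:rough}.

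The obstacle to \eqref{eq:intro} is the far field. By the antilocality of $A$ \cite{GSU}, a function supported far away from an element can produce a residual of essentially any shape on it. Hence the residual does not lie in a local finite dimensional space, and the bubble function argument for efficiency is unavailable. We show instead that large far fields are rare: they are controlled by the local dual norms of the residual in an $\ell^\mu$ quasi-norm with $\mu<1$. A number of additional bisections proportional to the size of the mesh is then enough to resolve all of them. This is the content of Section \ref{sec:residuals}, which is the main contribution of the paper. Section \ref{sec:fe} collects basic estimates, and Section \ref{sec:complexity} counts the elements marked by the algorithm.

From now on $n\ge2$ and $\W\subset\rn$ is a bounded Lipschitz polytope. We write $x\lesssim y$ if $x\le Cy$, with $C$ depending only on $\W$, $s$, the initial mesh and the fixed parameters of the method. No constant depends on the data.

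\subsection{Sobolev spaces}
Let $Q_\W=(\W\times\rn)\cup(\rn\times\W)$ and
\[
a(u,v)=\frac12\iint_{Q_\W}(u(x)-u(y))(v(x)-v(y))K(x-y)\,dx\,dy,\qquad \|v\|_s=a(v,v)^{1/2}.
\]
The space $\Hs$ of functions in $H^s(\rn)$ that vanish outside $\W$ is a Hilbert space with the norm $\|\cdot\|_s$, and $C_c^\infty(\W)$ is dense in it. For $r$ in its dual $H^{-s}(\W)$ and $D\subset\overline\W$ we put
\[
\rho_D(r)=\sup\{\langle r,\psi\rangle:\ \psi\in C_c^\infty(\operatorname{int}D),\ \|\psi\|_s\le1\},\qquad \|r\|_{-s}=\rho_\W(r).
\]
The Poincar\'e inequality gives $\rho_D(r)\lesssim(\diam D)^s\|r\|_{L^2(D)}$. If the functions $\psi_i$ have disjoint supports, at most two of the differences $\psi_i(x)-\psi_i(y)$ are nonzero at a given $(x,y)$. Hence $\|\sum\psi_i\|_s^2\le2\sum\|\psi_i\|_s^2$ and, by duality,
\begin{equation}\label{eq:super}
\sum_i\rho_{D_i}(r)^2\le2\rho_D(r)^2\qquad\text{if the }D_i\subset D\text{ have disjoint interiors.}
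\end{equation}

We also need a scale of spaces around $\Hs$. Fix $\nu_0\in(1,2)$ with $n(1/\nu_0-1/2)<\min\{s,1-s\}$, and let a prime denote the conjugate exponent. For $\nu\in[\nu_0,\nu_0']$ set
\[
\sigma=s+\frac n\nu-\frac n2,\qquad [v]_\nu^\nu=\iint_{\rn\times\rn}\frac{|v(x)-v(y)|^\nu}{|x-y|^{n+\sigma\nu}}\,dx\,dy.
\]
Then $0<\sigma<\min\{1,2s\}$. Let $X_\nu$ consist of the functions in $W^{\sigma,\nu}(\rn)$ that vanish outside $\W$, with the norm $[\cdot]_\nu$. Thus $X_2=\Hs$, and H\"older's inequality gives $|a(v,\phi)|\lesssim[v]_\nu[\phi]_{\nu'}$. Since $\sigma$ is affine in $1/\nu$ and $\W$ is Lipschitz, the spaces $X_\nu$ form a complex interpolation scale, and so do their duals \cite{Triebel}. We use Shneiberg's lemma in the following quantitative form \cite[Appendix A]{ABES}.

\begin{lemma}\label{lem:shneiberg}
Let a linear operator between two interpolation couples have norm at most $C_0$ at both endpoints. Suppose that it is bounded below by $c>0$ between the complex interpolation spaces of parameter $1/2$. Then it is bounded below by $c/8$ for all parameters in a neighborhood of $1/2$ that depends only on $c$ and $C_0$.
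\end{lemma}

\subsection{Bisection meshes}
Let $\T_0$ be a conforming simplicial mesh of $\W$ that satisfies the matching condition of \cite{Ste08}, and let $\TT$ be the uniformly shape regular family of its conforming refinements by newest vertex bisection. We denote by $\B(\T)$ the set of simplices that are bisected in passing from $\T_0$ to $\T$, so that $\#\B(\T)=\#\T-\#\T_0$. We write $\T\le\Sc$ if $\B(\T)\subset\B(\Sc)$. For $\M\subset\T$, the coarsest refinement of $\T$ in $\TT$ in which all of $\M$ is bisected is $\refine(\T,\M)$. The following facts are known.
\begin{itemize}
\item[(M1)] For $\T,\Sc\in\TT$, the sets $\B(\T)\cup\B(\Sc)$ and $\B(\T)\cap\B(\Sc)$ correspond to meshes $\T\vee\Sc$ and $\T\wedge\Sc$ in $\TT$ \cite{CKNS,DKS,DGS}.
\item[(M2)] If $\T_{\ell+1}=\refine(\T_\ell,\M_\ell)$ for $\ell\ge0$, then $\#\T_L-\#\T_0\lesssim\sum_{\ell<L}\#\M_\ell$ \cite{BDD,Ste08}.
\item[(M3)] Every element of $\refine(\T,\M)$ arises from an element of $\T$ by a uniformly bounded number of bisections \cite{GSS}.
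\end{itemize}

Elements are closed. For $T\in\T$, let $x_T$ be its barycenter, $h_T=|T|^{1/n}$, and let $S_T$ be the union of the elements that touch $T$. These are boundedly many and have comparable sizes. By a face $F$ we mean an $(n-1)$-dimensional face of an element, possibly on $\partial\W$. Its barycenter is $x_F$ and its diameter is $h_F$.

There is $c_0>0$ such that every element meeting the convex set
\[
U_T=\{x\in\rn:\dist(x,T)<c_0h_T\}
\]
touches $T$, and every element meeting $B(x_F,c_0h_F)$ contains $F$. To see this, consider the sum of the hat functions at the vertices of $T$, and the minimum of those at the vertices of $F$. Since $\overline\W$ is quasiconvex, their Lipschitz constants are $\lesssim h_T^{-1}$ and $\lesssim h_F^{-1}$. They equal $1$ on $T$ and $1/n$ at $x_F$, respectively, and vanish on the elements to be excluded. We also recall that
\begin{equation}\label{eq:density}
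|B(x,t)\setminus\W|\gtrsim t^n\qquad\text{for all }x\notin\W,\ t>0.
\end{equation}

\section{Statement of the problem}

\subsection{Direct formulation}
Let $f\in (H^s(\W))'$ and $g\in H^s(\W^c)$, and fix any $G\in H^s(\rn)$ that equals $g$ in $\W^c$. The weak solution of \eqref{eq:dirichlet} is the function $u\in G+\Hs$ with $a(u,v)=\langle f,v\rangle$ for all $v\in\Hs$. Thus $u-G$ solves the homogeneous problem with right hand side
\[
f_0=f-AG\in H^{-s}(\W).
\]
Until Section \ref{sec:rough} we assume that $f_0\in L^2(\W)$. This holds, for example, if $f\in L^2(\W)$ and $G\in H^{2s}(\rn)$. The support of $g$ may be unbounded.

Fix $p\ge1$ and let $\PP_p$ be the polynomials of degree at most $p$. The space $V_\T$ consists of the continuous functions on $\rn$ that vanish outside $\W$ and belong to $\PP_p$ on each element of $\T$. The Galerkin solution $u_\T\in G+V_\T$ satisfies $a(u_\T,v)=\langle f,v\rangle$ for all $v\in V_\T$. It minimizes $\|u-\cdot\|_s$ over $G+V_\T$.

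As in \cite{ABH}, we regard $\lambda=\mathcal N_su$ as an element of $\Lambda=(H^s(\W^c))'$ through the nonlocal Green formula. With a fixed bounded extension operator $E:H^s(\W^c)\to H^s(\rn)$, we define $\lambda$ and its approximation by
\[
\langle\lambda,\phi\rangle=a(u,E\phi)-\langle f,E\phi\rangle,\qquad
\langle\lambda_\T,\phi\rangle=a(u_\T,E\phi)-\langle f,E\phi\rangle .
\]
Clearly,
\begin{equation}\label{eq:lambda}
\|\lambda-\lambda_\T\|_\Lambda\lesssim\|u-u_\T\|_s .
\end{equation}

\subsection{The adaptive method}
Let $\beta=\max\{0,s-1/2\}$. We use the weight and the estimator of \cite{FMP}:
\[
\w_\T(x)=h_T^{s-\beta}\dist(x,\partial T)^\beta\quad(x\in T\in\T),\qquad r_\T=f_0-A(u_\T-G),
\]
\[
\eta(\T,\M)^2=\sum_{T\in\M}\|\w_\T r_\T\|_{L^2(T)}^2,\qquad \eta(\T)=\eta(\T,\T).
\]
Each bisection multiplies the weight by at most $2^{-(s-\beta)/n}$. Since $\beta<1/2$ and $\beta<s$, Hardy's inequality \cite[Section 1.4.4]{Grisvard} and scaling give
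\begin{equation}\label{eq:hardy}
\|\w_\T^{-1}z\|_{L^2(T)}\lesssim h_T^{-s}\|z\|_{L^2(T)}+|z|_{H^s(T)} .
\end{equation}
In particular, $\rho_T(r)\lesssim\|\w_\T r\|_{L^2(T)}$.

Fix $\theta\in(0,1)$ and $C_{\rm mark}\ge1$. Starting from $\T_0$, the algorithm computes $u_\ell=u_{\T_\ell}$ and $\eta_\ell=\eta(\T_\ell)$ and selects $\M_\ell\subset\T_\ell$ with
\begin{equation}\label{eq:bulk}
\eta(\T_\ell,\M_\ell)^2\ge\theta\,\eta_\ell^2 .
\end{equation}
The cardinality of $\M_\ell$ is at most $C_{\rm mark}$ times the least possible one. Then $\T_{\ell+1}=\refine(\T_\ell,\M_\ell)$. We write $\lambda_\ell=\lambda_{\T_\ell}$.

Finally, fix any $m\ge0$, and let $\Pi_\T$ be the elementwise $L^2$-projection onto $\PP_m$. With $h_\T|_T=h_T$, the oscillation and the total error are
\[
\osc(\T)=\|h_\T^s(f_0-\Pi_\T f_0)\|_{L^2(\W)},\qquad \err(\T)=\|u-u_\T\|_s+\osc(\T).
\]
The algorithm does not use $m$.

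\section{Finite element estimates}\label{sec:fe}

For $\nu=2$ and $p=1$, the main estimates of this section are due to \cite{FMP}. We need them for all degrees and for $\nu\ne2$, so we give direct proofs. Throughout the section, $\nu\in[\nu_0,\nu_0']$.

\subsection{Interpolation}
For $v\in X_\nu$ and $T\in\T$, let $c_T$ be the mean of $v$ over $T$, and set
\[
d_T^\nu=\int_T\int_\rn\frac{|v(x)-v(y)|^\nu}{|x-y|^{n+\sigma\nu}}\,dy\,dx,\qquad\text{so that}\quad\sum_Td_T^\nu\le[v]_\nu^\nu .
\]
Jensen's inequality and the identity $\sigma-n/\nu=s-n/2$ give
\begin{equation}\label{eq:mean}
\Big(\fint_{B(x_T,t)}|v-c_T|^\nu\Big)^{1/\nu}\lesssim\Big(\frac t{h_T}\Big)^\sigma h_T^{s-n/2}d_T\qquad(t\ge h_T).
\end{equation}
By \eqref{eq:density}, it follows that
\begin{equation}\label{eq:meanb}
|c_T|\lesssim h_T^{s-n/2}d_T\qquad\text{if }U_T\not\subset\W .
\end{equation}

Let $J$ be a Scott--Zhang projection onto $V_\T$ \cite{SZ} of the following kind. For each interior Lagrange node $z$ we choose any element $T_z\ni z$, and take as $Jv(z)$ the value at $z$ of the $L^2(T_z)$-projection of $v$ onto $\PP_p$. At boundary nodes, $Jv=0$.

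\begin{lemma}\label{lem:sz}
For every choice of the elements $T_z$,
\begin{equation}\label{eq:sz}
[Jv]_\nu\lesssim[v]_\nu,\qquad \|h_\T^{-s}(v-Jv)\|_{L^2(\W)}+\|\w_\T^{-1}(v-Jv)\|_{L^2(\W)}\lesssim\|v\|_s .
\end{equation}
If $\nu\le2$ and $z\in V_\T$ is supported in $k$ elements, then
\begin{equation}\label{eq:bernstein}
[z]_\nu\lesssim k^{1/\nu-1/2}\|h_\T^{-s}z\|_{L^2(\W)} .
\end{equation}
\end{lemma}

\begin{proof}
We begin with a localization in the spirit of \cite{Faermann}. Let $z$ be any function vanishing outside $\W$. At the cost of a factor $2$, the integral defining $[z]_\nu^\nu$ can be restricted to the pairs with $|z(x)|\ge|z(y)|$. For these pairs $|z(x)-z(y)|\le2|z(x)|$, and so
\begin{equation}\label{eq:local}
[z]_\nu^\nu\lesssim\sum_T\Big(h_T^{-\sigma\nu}\|z\|_{L^\nu(T)}^\nu+\int_T\int_{|y-x|<c_0h_T}\frac{|z(x)-z(y)|^\nu}{|x-y|^{n+\sigma\nu}}\,dy\,dx\Big).
\end{equation}
If $z\in V_\T$, inverse inequalities bound the summand by $C(h_T^{-s}\|z\|_{L^2(S_T)})^\nu$. H\"older's inequality then yields \eqref{eq:bernstein}.

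The operator $J$ reproduces constants on $T$ unless $T$ touches $\partial\W$. Hence \eqref{eq:mean} and \eqref{eq:meanb} give $\|Jv-c_T\|_{L^\infty(T)}\lesssim h_T^{s-n/2}d_T$. Therefore
\[
\|v-Jv\|_{L^\nu(T)}\lesssim h_T^\sigma d_T,\qquad\|\nabla Jv\|_{L^\infty(T)}\lesssim h_T^{s-n/2-1}d_T .
\]
Inserting these bounds in \eqref{eq:local} with $z=v-Jv$ gives $[v-Jv]_\nu\lesssim[v]_\nu$. The second inequality in \eqref{eq:sz} follows from the case $\nu=2$ and \eqref{eq:hardy}.
\end{proof}

\subsection{Inverse estimate and convergence}
Let $w$ be Lipschitz on $\rn$ and of class $C^2$ in $T$, and put
\[
N_T(w)=\|w\|_{L^\infty(\rn)}+h_T\|\nabla w\|_{L^\infty(\rn)}+h_T^2\|D^2w\|_{L^\infty(T)} .
\]
For $x\in T$, split the integral defining $Aw(x)$ at the radii $\dist(x,\partial T)$ and $\diam T$. This gives
\[
|Aw(x)|\lesssim N_T(w)\Big(h_T^{-2s}+h_T^{-1}\int_{\dist(x,\partial T)}^{\diam T}t^{-2s}\,dt\Big),
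\]
and integration over $T$ leads to
\begin{equation}\label{eq:near}
\|\w_\T Aw\|_{L^2(T)}\lesssim h_T^{n/2-s}N_T(w).
\end{equation}
The pointwise bound is integrable over $T$ and also holds for the truncated singular integrals. Thus, for $v\in V_\T$, the distribution $Av$ coincides in $\W$ with the function defined pointwise off the faces.

Fix cutoffs $\chi_T\in C_c^\infty(U_T)$ with $0\le\chi_T\le1$ and $|D^k\chi_T|\lesssim h_T^{-k}$ for $k\le2$, such that $\chi_T=1$ within distance $c_0h_T/2$ of $T$.

\begin{proposition}\label{prop:inverse}
For all $v\in V_\T$ we have $\sum_{T\in\T}\|\w_\T Av\|_{L^2(T)}^\nu\lesssim[v]_\nu^\nu$.
\end{proposition}

\begin{proof}
Let $w=\chi_T(v-c_T)$. By \eqref{eq:mean}, \eqref{eq:meanb} and inverse inequalities on the elements of $S_T$, we have $N_T(w)\lesssim h_T^{s-n/2}d_T$. So \eqref{eq:near} gives $\|\w_\T Aw\|_{L^2(T)}\lesssim d_T$. For $x\in T$, we apply \eqref{eq:mean} on dyadic annuli and use $\sigma<2s$:
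\[
|A(v-w)(x)|=\Big|\int_\rn(1-\chi_T(y))(v(y)-c_T)K(x-y)\,dy\Big|\lesssim h_T^{-s-n/2}d_T .
\]
Thus $\|\w_\T Av\|_{L^2(T)}\lesssim d_T$, and we sum over $T$.
\end{proof}

\begin{proposition}\label{prop:basic}
For $\T\le\Sc$ in $\TT$,
\begin{gather}
\|u-u_\T\|_s\lesssim\eta(\T),\label{eq:rel}\\
\eta(\Sc)\le\|\w_\Sc r_\T\|_{L^2(\W)}+C\|u_\Sc-u_\T\|_s\lesssim\eta(\T).\label{eq:mon}
\end{gather}
Moreover, there is $\xi\in(0,1)$ such that any sequence $\T_{\ell+1}=\refine(\T_\ell,\M_\ell)$ in $\TT$ satisfying \eqref{eq:bulk}, whatever its first mesh, obeys
\begin{equation}\label{eq:linear}
\eta_{\ell+k}\lesssim\xi^k\eta_\ell\qquad(k,\ell\ge0).
\end{equation}
\end{proposition}

\begin{proof}
By density and \eqref{eq:hardy}, $a(u-u_\T,\phi)=\int_\W r_\T\phi$ for all $\phi\in\Hs$. Take $\phi=e-Je$ with $e=u-u_\T$. Galerkin orthogonality and \eqref{eq:sz} give \eqref{eq:rel}. The first inequality in \eqref{eq:mon} is Proposition \ref{prop:inverse} on $\Sc$ with $\nu=2$. The second follows from $\w_\Sc\le\w_\T$ and $\|u_\Sc-u_\T\|_s\le\|u-u_\T\|_s$.

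For \eqref{eq:linear} we argue as in \cite{CKNS}. The weight is reduced by a fixed factor on marked elements. So \eqref{eq:bulk}, \eqref{eq:mon} and Young's inequality give $\eta_{\ell+1}^2\le\xi_0\eta_\ell^2+C_0\|u_{\ell+1}-u_\ell\|_s^2$ with $\xi_0<1$. By orthogonality, $\Delta_\ell=\eta_\ell^2+C_0\|u-u_\ell\|_s^2$ satisfies $\Delta_{\ell+1}\le\Delta_\ell-(1-\xi_0)\eta_\ell^2$. Since $\Delta_\ell\lesssim\eta_\ell^2$, the sequence $\Delta_\ell$ contracts.
\end{proof}

\section{Regularity of residuals}\label{sec:residuals}

In this section we fix a mesh $\T$, a function $v\in V_\T$, and a possibly discontinuous $P$ that belongs to $\PP_m$ on each element. We study
\[
r=P-Av,\qquad \rho_T=\rho_T(r).
\]
Galerkin orthogonality plays no role here. Set
\[
\mu=\frac1{2(p+n)},\qquad M_0=\frac n\mu=2n(p+n).
\]

Let $q_T\in\PP_p$ be the polynomial that agrees with $v$ on $T$. For almost every $x\in\rn$, let $q_x=q_T$ if $x\in T$, and $q_x=0$ if $x\notin\W$. For a face $F$, let $j_F\in\PP_p$ be the difference of the polynomials on its two sides, with either sign. For almost every pair $(x,y)$, the segment $[x,y]$ crosses faces transversally at their relative interiors, and
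\begin{equation}\label{eq:segment}
q_x-q_y=\sum_{F\cap[x,y]\ne\emptyset}\pm j_F .
\end{equation}
We measure the jumps and the far field of $v$ by
\[
\kappa_F=h_F^{n/2-s}\|j_F\|_{L^\infty(B(x_F,h_F))},\qquad
\tau_T=h_T^{n/2+s+M_0}\int_\rn\frac{|v(y)-q_T(y)|}{(h_T+|y-x_T|)^{n+2s+M_0}}\,dy .
\]
The integral is finite because $M_0>p$. The quantities $\rho_T$, $\kappa_F$ and $\tau_T$ all scale like the energy norm under dilations.

\subsection{Local estimates}
Suppose that $w$ is Lipschitz, has compact support, and equals $q\in\PP_p$ in an open set $O$. Then $Aw$ is smooth in $O$, and
\begin{equation}\label{eq:far}
\partial^\alpha Aw(x)=-\int_\rn(w(y)-q(y))\,\partial^\alpha K(x-y)\,dy\qquad(x\in O,\ |\alpha|>p).
\end{equation}
Indeed, let $\zeta\in C_c^\infty(\rn)$ equal $1$ near the origin and let $\zeta_R=\zeta(\cdot/R)$. For large $R$, the function $w-q\zeta_R$ vanishes near $x$, so $A(w-q\zeta_R)$ may be differentiated under the integral sign. By scaling, $\partial^\alpha A(q\zeta_R)(x)=O(R^{p-2s-|\alpha|})$. Letting $R\to\infty$ proves \eqref{eq:far}.

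A jump of $v$ produces a singularity in $r$ that a smooth far field cannot cancel at all small scales. The first lemma quantifies this. Note that the power of $\delta$ in front of $\rho_T$ does not depend on $M$.

\begin{lemma}\label{lem:jump}
Let $M\ge\max\{M_0,m+1\}$ be an integer and let $F$ be a face of $T$. Then, for all $\delta\in(0,1]$,
\[
\kappa_F\le C_M\big(\delta^{s-n/2-p}\rho_T+\delta^{M+2s-p}\tau_T\big).
\]
\end{lemma}

\begin{proof}
After a similarity we may assume that $h_T=1$, $x_F=0$ and $T\subset\{x_n\ge0\}$. There is a fixed $c_1>0$ such that the upper half of $B(0,2c_1)$ lies in $T$, while the lower half lies in the neighboring element or outside $\W$. Choosing the sign of $j=j_F$ suitably, we have
\[
v-q_T=j\,\mathbf 1_{\{y_n<0\}}\qquad\text{in }B(0,2c_1).
\]
Fix a norm $|\cdot|$ on $\PP_p$. Then $\kappa_F\lesssim|j|\lesssim\tau_T$.

Let $B^+=B(0,c_1)\cap\{x_n>0\}$, and define for $q\in\PP_p$ and $x_n>0$
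\[
\mathcal Kq(x)=\int_{\{y_n<0\}}q(y)\,\partial_n^MK(x-y)\,dy .
\]
Since $\partial_n^MP=0$ in $T$, formula \eqref{eq:far} shows that
\begin{equation}\label{eq:sing}
|\partial_n^Mr-\mathcal Kj|\le C_M(\tau_T+|j|)\le C_M\tau_T\qquad\text{in }B^+ .
\end{equation}
By homogeneity,
\begin{equation}\label{eq:homog}
\mathcal K[q(t\,\cdot)](x)=t^{M+2s}\,\mathcal Kq(tx)\qquad(t>0).
\end{equation}

We claim that $\mathcal Kq$ does not vanish identically in $B^+$ unless $q=0$. Suppose that it does, with $q\ne0$. Write $q=y_n^k\tilde q$ with $\tilde q(\cdot,0)\not\equiv0$, and choose $x^0$ with $x^0_n=0$, $|x^0|<c_1$ and $\tilde q(x^0)\ne0$. As $t\to0$, the polynomials $t^{-k}q(x^0+ty)$ converge to $\tilde q(x^0)y_n^k$. Since $\mathcal K$ commutes with horizontal translations, \eqref{eq:homog} implies that $\mathcal K[y_n^k](e_n)=0$. However, integrating first in the horizontal variables gives
\[
\mathcal K[y_n^k](e_n)=c\int_{-\infty}^0t^k(1-t)^{-1-2s-M}\,dt\quad\text{with }c\ne0,
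\]
and this integral is not zero. The claim follows.

As $\PP_p$ has finite dimension, there are finitely many $\psi_i\in C_c^\infty(B^+)$ such that $|q|\le\max_i|\int\psi_i\,\mathcal Kq|$ for all $q\in\PP_p$. We apply this to $q=j(\delta\,\cdot)$ and use \eqref{eq:homog} and \eqref{eq:sing}:
\[
\delta^p|j|\lesssim|j(\delta\,\cdot)|\le C_M\,\delta^{M+2s}\Big(\tau_T+\max_i\Big|\int\psi_i(x)\,(\partial_n^Mr)(\delta x)\,dx\Big|\Big).
\]
After integration by parts, the last integral equals $\pm\delta^{-M-n}\langle r,(\partial_n^M\psi_i)(\cdot/\delta)\rangle$. This test function is supported in the interior of $T$, and its energy norm is at most $C_M\delta^{n/2-s}$. Hence $\delta^p|j|\le C_M(\delta^{M+2s}\tau_T+\delta^{s-n/2}\rho_T)$.
\end{proof}

Let $\rho_T^*$ and $\tau_T^*$ be the maxima of $\rho_{T'}$ and $\tau_{T'}$ over the elements $T'\subset S_T$.

\begin{lemma}\label{lem:localres}
For $M$ as above, $T\in\T$ and $\delta\in(0,1]$,
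\[
\|\w_\T r\|_{L^2(T)}\le C_M\big(\delta^{-p-n/2}\rho_T^*+\delta^{M-p}\tau_T^*\big).
\]
\end{lemma}

\begin{proof}
In this proof constants may depend on $M$. Let $\kappa_T^*$ be the sum of $\kappa_F$ over the faces that meet $U_T$. There are boundedly many of them, and each belongs to an element of $S_T$. Put $w=\chi_T(v-q_T)$. Since $U_T$ is convex, \eqref{eq:segment} gives $N_T(w)\lesssim h_T^{s-n/2}\kappa_T^*$. By \eqref{eq:hardy} and \eqref{eq:near},
\[
\rho_T(Aw)\lesssim\|\w_\T Aw\|_{L^2(T)}\lesssim\kappa_T^* .
\]
The function $v-w$ equals $q_T$ in a neighborhood of $T$, and $v-w-q_T=(1-\chi_T)(v-q_T)$. By \eqref{eq:far}, the function $\Phi=r+Aw=P-A(v-w)$ is smooth on $T$, and
\[
h_T^{M+s}|\Phi|_{H^M(T)}\lesssim\tau_T,\qquad\rho_T(\Phi)\lesssim\rho_T+\kappa_T^* .
\]

Split $T$ by repeated bisection into simplices $T'$ of size comparable to $\delta h_T$. The Bramble--Hilbert lemma and the equivalence of norms on $\PP_{M-1}$ give
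\[
\|\Phi\|_{L^2(T')}\lesssim(\delta h_T)^{-s}\rho_{T'}(\Phi)+(\delta h_T)^M|\Phi|_{H^M(T')} .
\]
Summing the squares with the help of \eqref{eq:super}, we find
\[
\|\w_\T r\|_{L^2(T)}\lesssim\kappa_T^*+h_T^s\|\Phi\|_{L^2(T)}\lesssim\delta^{-s}(\rho_T+\kappa_T^*)+\delta^M\tau_T .
\]
It remains to bound $\kappa_T^*$ by Lemma \ref{lem:jump}, with the same $\delta$.
\end{proof}

\subsection{Summation of the far fields}
The next estimate concerns piecewise polynomials only. A jump across a tiny face becomes very large when the polynomial $j_F$ is evaluated far away. On the other hand, few segments cross a tiny face. After taking the power $\mu$, the second effect outweighs the first. The use of dyadic polynomial approximation with an exponent below one is borrowed from the theory of Besov spaces \cite{DP}.

\begin{proposition}\label{prop:sum}
We have $\sum_T\tau_T^\mu\lesssim\sum_F\kappa_F^\mu$.
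\end{proposition}

\begin{proof}
For a dyadic cube $Q$ of side $t_Q$, let $kQ$ be the concentric cube of side $kt_Q$, and put
\[
\|q\|_Q=t_Q^{n/2-s}\|q\|_{L^\infty(Q)}\qquad(q\in\PP_p).
\]
If $Q'\subset3Q$ and $t_{Q'}\le t_Q$, then
\begin{equation}\label{eq:growth}
\|q\|_Q\lesssim(t_Q/t_{Q'})^{\alpha}\|q\|_{Q'},\qquad\alpha=p+n/2-s .
\end{equation}
Let $\D$ be the family of dyadic cubes $Q\subset\rn$ such that $5Q$ meets an element $T$ with $h_T\le t_Q$. If $Q\in\D$, every element $T'$ that meets $5Q$ has $h_{T'}\lesssim t_Q$. Indeed, if $c_0h_{T'}>\diam(5Q)$, then $T$ meets $U_{T'}$ and so has a size comparable to $h_{T'}$. For $Q\in\D$, define
\[
b_Q^\mu=\fint_{5Q}\fint_{5Q}\|q_x-q_y\|_Q^\mu\,dx\,dy .
\]

\emph{Step 1: from faces to cubes.} Let $F$ meet $5Q$, so that $h_F\lesssim t_Q$. Polynomial growth gives $\|j_F\|_Q\lesssim(t_Q/h_F)^\alpha\kappa_F$. For fixed $x\in5Q$, the points $y$ for which $[x,y]$ meets $F$ lie in a cone with vertex $x$ and solid angle $\lesssim(h_F/|x-x_F|)^{n-1}$. Averaging over $x$, the proportion of pairs in $5Q\times5Q$ whose segment meets $F$ is $\lesssim(h_F/t_Q)^{n-1}$.

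We raise \eqref{eq:segment} to the power $\mu$, use subadditivity, and average. Since $\mu\alpha\le1/2$ and $n\ge2$,
\[
b_Q^\mu\lesssim\sum_{F\cap5Q\ne\emptyset}\Big(\frac{h_F}{t_Q}\Big)^{n-1-\mu\alpha}\kappa_F^\mu\lesssim\sum_{F\cap5Q\ne\emptyset}\Big(\frac{h_F}{t_Q}\Big)^{1/2}\kappa_F^\mu .
\]
A given face meets $5Q$ for boundedly many cubes of each side $t_Q\gtrsim h_F$. Therefore
\begin{equation}\label{eq:step1}
\sum_{Q\in\D}b_Q^\mu\lesssim\sum_F\kappa_F^\mu .
\end{equation}

\emph{Step 2: from $L^\mu$ to $L^1$.} For $Q\in\D$, choose $q_Q$ among the polynomials $q_x$, $x\in5Q$, so that $\fint_{5Q}\|q_y-q_Q\|_Q^\mu\,dy\le b_Q^\mu$. Then
\begin{equation}\label{eq:portion}
\|q-q_Q\|_Q\lesssim b_Q\quad\text{if }q_y=q\text{ on a subset of }5Q\text{ of measure}\gtrsim t_Q^n .
\end{equation}
Let $Q'\subset3Q$ be dyadic with $t_{Q'}=t_Q/2$, so that $5Q'\subset5Q$. If $Q'\in\D$, averaging over $y\in5Q'$ gives
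\begin{equation}\label{eq:parent}
\|q_{Q'}-q_Q\|_Q\lesssim b_Q+b_{Q'} .
\end{equation}
If $Q'\notin\D$ and $y\in Q'$, then either $y\notin\W$ or $y$ lies in an element with $h_T>t_Q/2$. By \eqref{eq:density} or by shape regularity, the complement of $\W$ or that element fills a fixed portion of $B(y,t_Q)\subset5Q$. So \eqref{eq:portion} gives $\|q_y-q_Q\|_Q\lesssim b_Q$ for almost every $y\in Q'$. Recalling that $v(y)=q_y(y)$, we obtain
\[
\int_{Q'}|v-q_Q|\le
\begin{cases}
\int_{Q'}|v-q_{Q'}|+Ct_Q^{n/2+s}(b_Q+b_{Q'})&\text{if }Q'\in\D,\\
Ct_Q^{n/2+s}b_Q&\text{if }Q'\notin\D.
\end{cases}
\]
We apply this to the cubes $Q'$ that tile $3Q$, then to the children of those that belong to $\D$, and so on. The process ends, because $\D$ does not contain arbitrarily small cubes. The result is
\begin{equation}\label{eq:L1}
\int_{3Q}|v-q_Q|\lesssim t_Q^{n/2+s}\,\bar b_Q,\qquad
\bar b_Q=\sum_{\substack{Q'\in\D,\ Q'\subset3Q\\ t_{Q'}\le t_Q}}\Big(\frac{t_{Q'}}{t_Q}\Big)^{n/2+s}b_{Q'} .
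\end{equation}
Note that $b_Q\le\bar b_Q$. A cube $Q'$ lies in $3Q$ for at most $3^n$ cubes $Q$ of each larger or equal size. Subadditivity and a geometric series then give
\begin{equation}\label{eq:step2}
\sum_{Q\in\D}\bar b_Q^\mu\lesssim\sum_{Q\in\D}b_Q^\mu .
\end{equation}

\emph{Step 3: from cubes to elements.} Given $T$, let $Q_0\subset Q_1\subset\cdots$ be the dyadic cubes that contain $x_T$ and have sides $t_k=2^kt_0$, where $h_T\le t_0<2h_T$. All of them belong to $\D$. By \eqref{eq:portion}, $\|q_T-q_{Q_0}\|_{Q_0}\lesssim b_{Q_0}$. Telescoping with \eqref{eq:parent} and \eqref{eq:growth}, and then using \eqref{eq:L1}, we get
\[
\int_{3Q_k}|v-q_T|\lesssim t_k^{n/2+s}\sum_{i=0}^k2^{(k-i)\alpha}\,\bar b_{Q_i} .
\]
Outside $3Q_{k-1}$ we have $|y-x_T|\ge t_{k-1}$. Since $M_0+n/2+s>\alpha$,
\[
\tau_T\lesssim\sum_{k\ge0}2^{-k(M_0+n/2+s)}\sum_{i=0}^k2^{(k-i)\alpha}\,\bar b_{Q_i}\lesssim\sum_{i\ge0}2^{-iM_0}\,\bar b_{Q_i} .
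\]
Because $\mu M_0=n$, this gives
\[
\tau_T^\mu\lesssim\sum_{i\ge0}\frac{|T|}{|Q_i|}\,\bar b_{Q_i}^\mu .
\]
The elements for which a given $Q$ occurs among the $Q_i$ lie in a fixed dilate of $Q$, so their total volume is $\lesssim|Q|$. Hence $\sum_T\tau_T^\mu\lesssim\sum_{Q\in\D}\bar b_Q^\mu$, and \eqref{eq:step2} and \eqref{eq:step1} finish the proof.
\end{proof}

\begin{corollary}\label{cor:absorb}
We have $\sum_T\tau_T^\mu\lesssim\sum_T\rho_T^\mu$.
\end{corollary}

\begin{proof}
Use Proposition \ref{prop:sum} and Lemma \ref{lem:jump} with $M=\max\{M_0,m+1\}$. For all $\delta\in(0,1]$,
\[
\sum_T\tau_T^\mu\le C\delta^{\mu(s-n/2-p)}\sum_T\rho_T^\mu+C\delta^{\mu}\sum_T\tau_T^\mu .
\]
The sums are finite, so the last term can be absorbed for a fixed small $\delta$.
\end{proof}

\subsection{Efficiency after refinement}
We can now compare the weighted norm of $r$ with its dual norm.

\begin{theorem}\label{teo:inverse}
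Let $\T\in\TT$, $v\in V_\T$, and $r=P-Av$ with $P$ elementwise in $\PP_m$. There is a mesh $\T'\ge\T$ in $\TT$ such that
\[
\#\T'\lesssim\#\T\qquad\text{and}\qquad\|\w_{\T'}r\|_{L^2(\W)}\lesssim\|r\|_{-s} .
\]
On $\T$ itself, $\|\w_\T r\|_{L^2(\W)}\le C_\eps(\#\T)^\eps\|r\|_{-s}$ for every $\eps>0$.
\end{theorem}

\begin{proof}
We may assume that $r\ne0$. Put $N=\#\T$, $\bar\rho=N^{-1/2}\|r\|_{-s}$ and $\Theta_T=1+\tau_T^*/\bar\rho$. By \eqref{eq:super}, $\sum_T(\rho_T^*)^2\lesssim N\bar\rho^{\,2}$. Corollary \ref{cor:absorb} and the inequality $x^\mu\le1+x^2$ yield
\begin{equation}\label{eq:Theta}
\sum_T\Theta_T^\mu\lesssim N+\sum_T(\rho_T/\bar\rho)^\mu\lesssim N .
\end{equation}
Given $\eps>0$, take $M\ge\max\{M_0,m+1\}$ so large that $(p+n/2)/(M-p)\le\eps\mu$. Lemma \ref{lem:localres} with $\delta=\Theta_T^{-1/(M-p)}$ gives
\begin{equation}\label{eq:elementwise}
\|\w_\T r\|_{L^2(T)}\le C_\eps\big(\Theta_T^{\eps\mu}\rho_T^*+\bar\rho\big).
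\end{equation}
Since $\Theta_T^\mu\lesssim N$, the last assertion of the theorem follows.

Now fix $\eps=(s-\beta)/n$, and let $k_T$ be the least integer with $2^{k_T}\ge\Theta_T^\mu$. Let $\B$ consist of $\B(\T)$ and, for each $T\in\T$, of the simplices obtained from $T$ by fewer than $k_T$ bisections. This set contains the ancestors of its members, and $\#\B\lesssim N$ by \eqref{eq:Theta}. Starting from $\T_0$, mark all elements that belong to $\B$, refine, and repeat until no such element is left. Each simplex is marked at most once. The final mesh $\T'$ satisfies $\B\subset\B(\T')$, and $\#\T'\lesssim N$ by (M2).

On $T\in\T$ we have $\w_{\T'}\le2^{-\eps k_T}\w_\T\le\Theta_T^{-\eps\mu}\w_\T$. Hence \eqref{eq:elementwise} gives
\[
\|\w_{\T'}r\|_{L^2(\W)}^2\lesssim\sum_T\big((\rho_T^*)^2+\bar\rho^{\,2}\big)\lesssim\|r\|_{-s}^2 .\qedhere
\]
\end{proof}

\begin{theorem}\label{teo:efficiency}
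Let $f_0\in L^2(\W)$. Every $\T\in\TT$ has a refinement $\T'\in\TT$ with
\[
\#\T'\lesssim\#\T\qquad\text{and}\qquad\eta(\T')\lesssim\err(\T).
\]
Moreover, $\eta(\T)\le C_\eps(\#\T)^\eps\err(\T)$ for every $\eps>0$.
\end{theorem}

\begin{proof}
Apply Theorem \ref{teo:inverse} with $v=u_\T-G$ and $P=\Pi_\T f_0$, so that $r_\T=r+(f_0-P)$. The function $f_0-P$ has mean zero on every element. The Poincar\'e inequality in $H^s(T)$ therefore gives $\|f_0-P\|_{-s}\lesssim\osc(\T)$. Since $\|r_\T\|_{-s}=\|u-u_\T\|_s$, we get $\|r\|_{-s}\lesssim\err(\T)$. Also, $\|\w_\T(f_0-P)\|_{L^2(\W)}\lesssim\osc(\T)$. This proves the second assertion, and shows that $\|\w_{\T'}r_\T\|_{L^2(\W)}\lesssim\err(\T)$. The first assertion now follows from \eqref{eq:mon} and $\|u_{\T'}-u_\T\|_s\le\|u-u_\T\|_s$.
\end{proof}

\section{Complexity of the adaptive method}\label{sec:complexity}

Theorem \ref{teo:efficiency} turns a mesh with a small total error into a mesh with a small estimator. It remains to show that the algorithm does as well as any mesh of the latter kind.

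\subsection{Common coarsenings}
The lattice structure of $\TT$ was brought into the analysis of adaptive methods in \cite{DKS}. We need the following property of it.

\begin{lemma}\label{lem:meet}
For all $\T,\Sc\in\TT$ we have $\eta(\T\wedge\Sc)\lesssim\eta(\T)+\eta(\Sc)$.
\end{lemma}

\begin{proof}
Let $\mathcal W=\T\wedge\Sc$. Each of its elements belongs to $\T$ or to $\Sc$. Call $T\in\T$ fine if it is contained in an element of $\Sc$. Define $J$ on $\T$ by choosing $T_z$ fine whenever the node $z$ lies in a fine element.

If $v\in V_\Sc$, then $Jv=v$ on all fine elements. An element of $\mathcal W\setminus\T$ belongs to $\Sc$ and is a union of fine elements. Therefore $Jv$ is a polynomial on every element of $\mathcal W$, that is, $Jv\in V_{\mathcal W}$. By best approximation, \eqref{eq:sz} and \eqref{eq:rel},
\[
\|u-u_{\mathcal W}\|_s\le\|u-G-J(u_\Sc-G)\|_s\le\|u-u_\T\|_s+\|J(u_\T-u_\Sc)\|_s\lesssim\eta(\T)+\eta(\Sc).
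\]
On $\mathcal W\cap\T$ the weights $\w_{\mathcal W}$ and $\w_\T$ agree. Proposition \ref{prop:inverse} on $\T$ gives
\[
\eta(\mathcal W,\mathcal W\cap\T)\le\eta(\T)+C\|u_\T-u_{\mathcal W}\|_s\le\eta(\T)+C\|u-u_{\mathcal W}\|_s .
\]
The same argument applies on $\mathcal W\cap\Sc$.
\end{proof}

\subsection{The marked sets}
To avoid a smallness condition on $\theta$, we adapt the argument of Diening and Storn \cite{DS} for the Poisson equation. It combines the stability of the Ritz projection in a space slightly off the energy space with best $N$-term approximation. Shneiberg's lemma was applied to nonlocal forms in a similar way in \cite{ABES}.

\begin{lemma}\label{lem:ritz}
There is $\nu\in(\nu_0,2)$, independent of $\T$, such that the $a$-orthogonal projection $R$ onto $V_\T$ satisfies $[Rz]_\nu\lesssim[z]_\nu$ for all $z\in X_\nu\cap\Hs$.
\end{lemma}

\begin{proof}
Define $\langle\mathcal Av,\phi\rangle=a(Jv,J\phi)+a(v-Jv,\phi-J\phi)$. By \eqref{eq:sz}, the operator $\mathcal A:X_\nu\to(X_{\nu'})'$ is bounded for $\nu=\nu_0$ and $\nu=\nu_0'$, uniformly in $\T$. For $\nu=2$ we have $\langle\mathcal Av,v\rangle\ge\frac12\|v\|_s^2$. After complexification, Lemma \ref{lem:shneiberg} provides a fixed $\nu<2$ for which $\mathcal A$ is uniformly bounded below. Finally,
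\[
\langle\mathcal ARz,\phi\rangle=a(Rz,J\phi)=a(z,J\phi)\lesssim[z]_\nu[\phi]_{\nu'} .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:marking}
Let $\T\le\Sc$, and let every element of $\Sc$ arise from an element of $\T$ by at most $b$ bisections. If $\eta(\Sc)\le\frac12\sqrt{1-\theta}\,\eta(\T)$, then there is $\M\subset\T$ with
\[
\eta(\T,\M)^2\ge\theta\,\eta(\T)^2\qquad\text{and}\qquad\#\M\le C_b\,(\#\Sc-\#\T).
\]
\end{lemma}

\begin{proof}
Let $k=\#\Sc-\#\T$. If $k=0$, then $\eta(\T)=0$ and we take $\M=\emptyset$. Otherwise, let $w=u_\Sc-u_\T$ and $z=w-Jw\in V_\Sc$, where $J$ and $R$ refer to $\T$. Since $Rw=0$, we have $w=z-Rz$.

The function $z$ vanishes on $T\in\T$ unless an element of $S_T$ has been bisected. Since $\#(\T\setminus\Sc)\le k$, it is supported in at most $C2^bk$ elements of $\Sc$. Moreover, $h_\Sc\ge2^{-b/n}h_\T$. With $\nu$ from Lemma \ref{lem:ritz}, the estimates \eqref{eq:bernstein} on $\Sc$, \eqref{eq:sz} on $\T$ and \eqref{eq:rel} give
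\[
[w]_\nu\lesssim[z]_\nu\le C_bk^{1/\nu-1/2}\|w\|_s\le C_bk^{1/\nu-1/2}\eta(\T).
\]

For $T\in\T\cap\Sc$, put $y_T=\|\w_\Sc Aw\|_{L^2(T)}$. Proposition \ref{prop:inverse} gives $\|y\|_{\ell^\nu}\lesssim[w]_\nu$. For an integer $H\ge1$, let $\M$ consist of $\T\setminus\Sc$ and of the $Hk$ elements with the largest $y_T$, or of all of $\T$ if there are not that many. Each remaining $y_T$ is at most $(Hk)^{-1/\nu}\|y\|_{\ell^\nu}$. Hence their $\ell^2$ norm is at most $(Hk)^{1/2-1/\nu}\|y\|_{\ell^\nu}$, and
\[
\eta(\T,\T\setminus\M)\le\eta(\Sc)+C_bH^{1/2-1/\nu}\eta(\T).
\]
For $H$ large in terms of $b$ and $\theta$, this is at most $\sqrt{1-\theta}\,\eta(\T)$.
\end{proof}

\subsection{Optimality}
The comparison with a given mesh proceeds by charging the marked elements to the bisections that this mesh has in common with the next few adaptive steps.

\begin{proposition}\label{prop:count}
There are $c_*,C_*>0$ such that, for all $L\ge0$ and $\T^*\in\TT$,
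\[
\eta(\T^*)\le c_*\eta_L\quad\Longrightarrow\quad\#\T_L\le C_*\#\T^* .
\]
\end{proposition}

\begin{proof}
For an integer $k\ge1$ and $\ell<L$, set $\Sc_\ell=\T_\ell\vee(\T_{\ell+k}\wedge\T^*)$. By \eqref{eq:mon}, Lemma \ref{lem:meet} and \eqref{eq:linear},
\[
\eta(\Sc_\ell)\lesssim\eta_{\ell+k}+\eta(\T^*)\lesssim(\xi^k+c_*)\,\eta_\ell .
\]
Fix $k$ and $c_*$ so that $\eta(\Sc_\ell)\le\frac12\sqrt{1-\theta}\,\eta_\ell$. Since $\T_\ell\le\Sc_\ell\le\T_{\ell+k}$, property (M3) allows us to apply Lemma \ref{lem:marking} with a fixed $b$. The near minimality of $\M_\ell$ gives
\[
\#\M_\ell\lesssim\#\Sc_\ell-\#\T_\ell=\#\Big(\B(\T^*)\cap\big(\B(\T_{\ell+k})\setminus\B(\T_\ell)\big)\Big).
\]
The sets $\B(\T_\ell)$ increase with $\ell$, so a simplex belongs to $\B(\T_{\ell+k})\setminus\B(\T_\ell)$ for at most $k$ values of $\ell$. Thus $\sum_{\ell<L}\#\M_\ell\lesssim k\,\#\B(\T^*)$, and (M2) concludes the proof.
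\end{proof}

We arrive at the main result. Estimate \eqref{eq:intro} is its case $\gamma=1$.

\begin{theorem}\label{teo:main}
Let $\W\subset\rn$, $n\ge2$, be a bounded Lipschitz polytope, and let $s\in(0,1)$, $p\ge1$, $m\ge0$ and $\theta\in(0,1)$. For every $\gamma>0$ there is a constant $C_\gamma$, independent of $f$, $g$ and $G$, with the following property. If $f_0\in L^2(\W)$, $\T\in\TT$ and $\#\T_\ell\ge C_\gamma\#\T$, then
\[
\|u-u_\ell\|_s+\|\lambda-\lambda_\ell\|_\Lambda+\eta_\ell\le\gamma\big(\|u-u_\T\|_s+\osc(\T)\big).
\]
\end{theorem}

\begin{proof}
By \eqref{eq:lambda} and \eqref{eq:rel}, the left hand side is at most $C_1\eta_\ell$. Take $\T'$ from Theorem \ref{teo:efficiency} and refine it repeatedly, marking all elements each time. By \eqref{eq:linear} and (M3), a number of steps independent of the data and of $\T$ produces a mesh $\T^*$ with
\[
\eta(\T^*)\le c_*C_1^{-1}\gamma\err(\T),\qquad\#\T^*\le C_2\#\T,
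\]
where $C_2$ depends on $\gamma$. If the conclusion fails, then $\eta(\T^*)\le c_*\eta_\ell$. Proposition \ref{prop:count} then gives $\#\T_\ell\le C_*C_2\#\T$. So any $C_\gamma>C_*C_2$ will do.
\end{proof}

\begin{remark}
If $f_0$ is a piecewise polynomial on $\T_0$, we may choose $m$ so that the oscillation vanishes. The algorithm is then instance optimal for the energy error alone. In general, any bound $\min_{\#\T\le N}\err(\T)\le\varphi(N)$, algebraic or not, is inherited by the adaptive solutions in the form $\varphi(\#\T_\ell/C)$. This applies, for example, to the estimates on graded bisection meshes in \cite{BN}, after an overlay with a mesh that resolves the oscillation.
\end{remark}

\section{Data of finite energy and other kernels}\label{sec:rough}

Since the constant in Theorem \ref{teo:main} is uniform in the data, the theorem may be applied to approximations of data for which the estimator is not even defined. For the Poisson equation, the strategy of approximating the right hand side first appears in \cite{Ste07,CDN}. Here it covers the whole class in which \eqref{eq:dirichlet} was shown to be well posed in \cite{ABH}.

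\begin{corollary}\label{cor:rough}
Let $f\in(H^s(\W))'$, $g\in H^s(\W^c)$ and $\eps>0$. Let $P$ belong to $\PP_m$ on each element of a mesh $\Sc\in\TT$, with $\|f_0-P\|_{-s}\le\eps$. Run the algorithm with $P$ in place of $f_0$, and stop at the first $L$ with $\eta_L\le\eps$. Then
\[
\|u-u_L\|_s\lesssim\eps,\qquad\#\T_L\lesssim\#\Sc+\min\{\#\T:\ \T\in\TT,\ \|u-u_\T\|_s\le\eps\}.
\]
\end{corollary}

\begin{proof}
The algorithm stops by \eqref{eq:linear}. The exact solution $\hat u$ of the modified problem satisfies $\|u-\hat u\|_s\le\eps$, so the error bound follows from \eqref{eq:rel}. Let $\T$ attain the minimum. On $\Sc\vee\T$ the modified problem has no oscillation, and its Galerkin error is at most $2\eps$. If $L\ge1$, then $\eta_{L-1}>\eps$, and Theorem \ref{teo:main} with $\gamma=1/2$ forces $\#\T_{L-1}\lesssim\#(\Sc\vee\T)\le\#\Sc+\#\T$. By (M3), $\#\T_L\lesssim\#\T_{L-1}$. The case $L=0$ is trivial.
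\end{proof}

\begin{remark}
The proofs use neither an extension problem nor unique continuation. They apply to every even, positive kernel $K\in C^\infty(\rn\setminus\{0\})$ that is homogeneous of degree $-n-2s$. Rotation invariance entered only in the normalization of the face in Lemma \ref{lem:jump}. In general the operator $\mathcal K$ depends continuously on the rotation, so by compactness one finite family of test functions $\psi_i$ serves for all faces.
\end{remark}

\begin{remark}
We measure complexity by the number of elements, and we assume that integrals (including those involving $G$) and Galerkin solutions are computed exactly. The competing meshes are those obtained by bisection from $\T_0$, so anisotropic meshes are not included. We do not assert that $\eta(\T)\lesssim\err(\T)$ on every mesh; there, Theorem \ref{teo:efficiency} loses a factor $(\#\T)^\eps$. Finally, the assumption $n\ge2$ is used in Step 1 of Proposition \ref{prop:sum}.
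\end{remark}

\begin{thebibliography}{99}

\bibitem{AB} G. Acosta and J.P. Borthagaray, \emph{A fractional Laplace equation: regularity of solutions and finite element approximations}, SIAM J. Numer. Anal. 55 (2017).

\bibitem{ABH} G. Acosta, J.P. Borthagaray and N. Heuer, \emph{Finite element approximations of the nonhomogeneous fractional Dirichlet problem}, IMA J. Numer. Anal. 39 (2019); arXiv:1709.06592.

\bibitem{AG} M. Ainsworth and C. Glusa, \emph{Aspects of an adaptive finite element method for the fractional Laplacian: a priori and a posteriori error estimates, efficient implementation and multigrid solver}, Comput. Methods Appl. Mech. Engrg. 327 (2017).

\bibitem{ABES} P. Auscher, S. Bortz, M. Egert and O. Saari, \emph{Nonlocal self-improving properties: a functional analytic approach}, Tunis. J. Math. 1 (2019).

\bibitem{BDD} P. Binev, W. Dahmen and R. DeVore, \emph{Adaptive finite element methods with convergence rates}, Numer. Math. 97 (2004).

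\bibitem{BN} J.P. Borthagaray and R.H. Nochetto, \emph{Constructive approximation on graded meshes for the integral fractional Laplacian}, Constr. Approx. 57 (2023).

\bibitem{CFPP} C. Carstensen, M. Feischl, M. Page and D. Praetorius, \emph{Axioms of adaptivity}, Comput. Math. Appl. 67 (2014).

\bibitem{CKNS} J.M. Casc\'on, C. Kreuzer, R.H. Nochetto and K.G. Siebert, \emph{Quasi-optimal convergence rate for an adaptive finite element method}, SIAM J. Numer. Anal. 46 (2008).

\bibitem{CDN} A. Cohen, R. DeVore and R.H. Nochetto, \emph{Convergence rates of AFEM with $H^{-1}$ data}, Found. Comput. Math. 12 (2012).

\bibitem{DP} R. DeVore and V. Popov, \emph{Interpolation of Besov spaces}, Trans. Amer. Math. Soc. 305 (1988).

\bibitem{DGS} L. Diening, L. Gehring and J. Storn, \emph{Adaptive mesh refinement for arbitrary initial triangulations}, arXiv:2306.02674.

\bibitem{DKS} L. Diening, C. Kreuzer and R. Stevenson, \emph{Instance optimality of the adaptive maximum strategy}, Found. Comput. Math. 16 (2016).

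\bibitem{DS} L. Diening and J. Storn, \emph{Optimal AFEM convergence for any bulk parameter smaller than one}, arXiv:2610.39719.

\bibitem{DRV} S. Dipierro, X. Ros-Oton and E. Valdinoci, \emph{Nonlocal problems with Neumann boundary conditions}, Rev. Mat. Iberoam. 33 (2017).

\bibitem{Doerfler} W. D\"orfler, \emph{A convergent adaptive algorithm for Poisson's equation}, SIAM J. Numer. Anal. 33 (1996).

\bibitem{Faermann} B. Faermann, \emph{Localization of the Aronszajn--Slobodeckij norm and application to adaptive boundary element methods. Part II. The three-dimensional case}, Numer. Math. 92 (2002).

\bibitem{FMP} M. Faustmann, J.M. Melenk and D. Praetorius, \emph{Quasi-optimal convergence rate for an adaptive method for the integral fractional Laplacian}, Math. Comp. 90 (2021); arXiv:1903.10409.

\bibitem{GSS} D. Gallistl, M. Schedensack and R. Stevenson, \emph{A remark on newest vertex bisection in any space dimension}, Comput. Methods Appl. Math. 14 (2014).

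\bibitem{Gantumur} T. Gantumur, \emph{Adaptive boundary element methods with convergence rates}, Numer. Math. 124 (2013).

\bibitem{GSU} T. Ghosh, M. Salo and G. Uhlmann, \emph{The Calder\'on problem for the fractional Schr\"odinger equation}, Anal. PDE 13 (2020).

\bibitem{Grisvard} P. Grisvard, \emph{Elliptic problems in nonsmooth domains}, Pitman, 1985.

\bibitem{NvPZ} R.H. Nochetto, T. von Petersdorff and C.-S. Zhang, \emph{A posteriori error analysis for a class of integral equations and variational inequalities}, Numer. Math. 116 (2010).

\bibitem{SZ} L.R. Scott and S. Zhang, \emph{Finite element interpolation of nonsmooth functions satisfying boundary conditions}, Math. Comp. 54 (1990).

\bibitem{Ste07} R. Stevenson, \emph{Optimality of a standard adaptive finite element method}, Found. Comput. Math. 7 (2007).

\bibitem{Ste08} R. Stevenson, \emph{The completion of locally refined simplicial partitions created by bisection}, Math. Comp. 77 (2008).

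\bibitem{Triebel} H. Triebel, \emph{Function spaces in Lipschitz domains and on Lipschitz manifolds. Characteristic functions as pointwise multipliers}, Rev. Mat. Complut. 15 (2002).

\end{thebibliography}

\end{document}
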